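\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newenvironment{subproof}{\begin{proof}[Subproof]}{\end{proof}}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{List $k$-colorable graphs are list $(2ka:a)$-colorable\\ for polynomially large $a$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is \emph{list $(b:a)$-colorable} if, whenever each vertex is offered $b$ colors, each vertex can keep $a$ of them
so that no color is kept at both ends of an edge. Erd\H{o}s, Rubin and Taylor asked whether list $k$-colorable graphs are
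list $(ka:a)$-colorable. The answer is negative, and the known general substitute requires lists of size exponential in $k$.
We prove that lists of size $O(ak^2\log^2k)$ always suffice, and that lists of size $2ka$ suffice once $a$ exceeds a fixed
power of $k$. Both bounds follow from a structural theorem which determines the list chromatic number of every graph, up to a
polynomial, from its chromatic number and an expansion parameter. We also obtain polynomial bounds on the list chromatic
number of a union of two graphs and on the list packing number.
\end{abstract}

Many theorems on list coloring stay true when every vertex must receive $a$ colors and the lists are $a$ times longer, but they
have had to be proved anew in this setting. For instance, Postle~\cite{postle} showed that the graphs of girth at least five
which are critical for list $3$-coloring form a strongly hyperbolic family. To obtain the same conclusion for $a$ colors chosen from lists
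of size $3a$, Dvo\v{r}\'ak and Hu~\cite{dh} had to rebuild the coloring theorems on which his argument rests. In this paper
we ask how much can be deduced from list $k$-colorability alone, with no other information about the graph.

Let us fix the terminology. Graphs are finite and simple, and logarithms are natural unless a base is shown.
Given a list assignment $L$ for a graph $G$, a \emph{set coloring from $L$} is a choice of sets $\varphi(v)\subseteq L(v)$
such that $\varphi(u)\cap\varphi(v)=\emptyset$ for every edge $uv$. It is an \emph{$(L:a)$-coloring} if all these sets have size $a$.
The graph is \emph{list $(b:a)$-colorable} if it has an $(L:a)$-coloring whenever all lists have size at least $b$.
It is \emph{list $k$-colorable} if it is list $(k:1)$-colorable, and $\ch(G)$ is the least such $k$.

Erd\H{o}s, Rubin and Taylor~\cite{ert} asked whether list $(b:a)$-colorability is preserved when both parameters are multiplied
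by the same integer, and in particular whether list $k$-colorable graphs are list $(ka:a)$-colorable.
Dvo\v{r}\'ak, Hu and Sereni~\cite{dhs} found a counterexample with $k=4$ and $a=2$. Recently, Hu and Li~\cite{huli} and
Gu and Xu~\cite{guxu} showed that no additive constant repairs the statement, even for $a=2$. Taking $a$ large does not repair it either.

\begin{theorem}[Gu and Xu~\cite{guxu}]\label{thm-guxu}
For all integers $s\ge0$ and $a\ge7s+2$, some list $3$-colorable planar graph is not list $(3a+s:a)$-colorable.
\end{theorem}

In the positive direction, Alon, Tuza and Voigt~\cite{atv} proved that for each graph $G$, the least ratio $b/a$ such that $G$ is
list $(b:a)$-colorable equals the fractional chromatic number of $G$. However, the value of $a$ depends on $G$,
and Theorem~\ref{thm-guxu} shows that it has to. To our knowledge, the only bound valid for all list $k$-colorable graphs comes
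from the following result, whose exponent was later sharpened by Saxton and Thomason~\cite{st}.

\begin{theorem}[Alon~\cite{alon}]
Every list $k$-colorable graph is $2^{O(k)}$-degenerate.
\end{theorem}

Greedy coloring now shows that lists of size $2^{O(k)}a$ suffice. This argument cannot give a subexponential bound,
since $\ch(K_{n,n})=O(\log n)$. Our main result replaces the exponential by a nearly quadratic function, and shows that for large $a$
the statement proposed by Erd\H{o}s, Rubin and Taylor is correct up to a factor of two.

\begin{theorem}\label{thm-main}
There exists a constant $C$ such that for all integers $k\ge2$ and $a\ge1$, every list $k$-colorable graph is list $(b:a)$-colorable
in each of the following cases:
\begin{itemize}
\item[(i)] $b\ge Cak^2\log^2k$;
\item[(ii)] $b\ge(2+\eps)ka+C\eps^{-44}k^3\log^2k$ for some $\eps\in(0,1]$;
\item[(iii)] $b\ge2ka$ and $a\ge k^C$.
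\end{itemize}
\end{theorem}

By Theorem~\ref{thm-guxu}, the factor $2$ in (iii) cannot be replaced by a number smaller than $22/21$.
We do not determine the best factor, and we do not know whether lists of size $O(k)$ suffice for $a=2$.

As observed in~\cite{ert}, one can color a union of two graphs by first choosing sets in one graph and then using them as lists in the
other. A positive answer to the question of Erd\H{o}s, Rubin and Taylor would thus have given $\ch(G_1\cup G_2)\le\ch(G_1)\ch(G_2)$.
We obtain an approximate form of this inequality.

\begin{corollary}\label{cor-union}
If $G_1$ is list $k_1$-colorable and $G_2$ is list $k_2$-colorable, where $2\le k_1\le k_2$, then
$\ch(G_1\cup G_2)\le3k_1k_2+O(k_1^3\log^2k_1)$. If moreover $k_2\ge k_1^C$, then $\ch(G_1\cup G_2)\le2k_1k_2$.
\end{corollary}

Our method also applies to list packing. The \emph{list packing number} of $G$ is the least positive integer $K$ such that for every assignment $L$
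of lists of size exactly $K$, there are $K$ proper colorings from $L$, no two of which agree at any vertex.
Cambie, Cames van Batenburg, Davies and Kang~\cite{ccdk} conjectured that it is $O(\ch(G))$, and used degeneracy to bound it
by an exponential function of $\ch(G)$.

\begin{theorem}\label{thm-pack}
For $k\ge2$, every list $k$-colorable graph has list packing number $O(k^{13}\log^2k)$.
\end{theorem}

Let us now describe the structure behind these results. For integers $t\ge1$ and $R\ge2$, we say that a graph $G$ is \emph{$(t,R)$-thin}
if for every $A\subseteq V(G)$, at most $R|A|$ vertices of $G$ have $t$ or more neighbors in $A$. A short random argument (Lemma~\ref{lemma-thin})
shows that list $k$-colorable graphs are $(k,k^{2k})$-thin. We prove that conversely, thinness and ordinary colorability together imply list colorability.

\begin{theorem}\label{thm-thin}
There exists a constant $C_1$ such that the following holds for every integer $a\ge1$ and every $\eps\in(0,1]$.
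Every $q$-colorable $(t,R)$-thin graph is list $(b:a)$-colorable for each integer
\[b\ge(t-1)a+(1+\eps)qa+C_1\eps^{-44}q\log^2(tR).\]
\end{theorem}

This is of interest already for $a=1$. Let $\sigma(G)$ be the least $t$ such that $G$ is $(t,2^t)$-thin.
The next corollary shows that each of $\ch(G)$ and $\chi(G)+\sigma(G)$ is bounded by a polynomial in the other.

\begin{corollary}\label{cor-char}
Every graph $G$ with at least one edge satisfies
\[\sigma(G)=O\bigl(\ch(G)\log\ch(G)\bigr)\qquad\text{and}\qquad\ch(G)=O\bigl(\chi(G)\sigma(G)^2\bigr).\]
Furthermore, an integer $k\ge2$ such that $k\le\ch(G)$ and $\ch(G)=O(\chi(G)k^2\log^2k)$ can be computed in polynomial time.
\end{corollary}

The usual way to exploit a $q$-coloring is to distribute the colors among its classes at random. This fails in large graphs even when the degrees
are bounded: some lists are divided badly, and since a color may lie in arbitrarily many lists, the local lemma does not apply.
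We use the following tool instead.

\begin{theorem}\label{thm-round}
Let $\Delta\ge3$, $K\ge1$ and $\delta\in(0,1]$ be real numbers such that $K\ge1000\delta^{-7}\log^2(\Delta K)$.
Let $H$ be a bipartite graph of maximum degree at most $\Delta$, and let $L$ assign lists of size at most $K$ to its vertices.
Let $\alpha:V(H)\to[0,1]$ satisfy $\alpha(u)+\alpha(v)\le1$ for every edge $uv$.
Then $H$ has a set coloring $\varphi$ from $L$ such that $|\varphi(v)|\ge\alpha(v)|L(v)|-2\delta K$ for every vertex $v$.
\end{theorem}

Yu and Yu~\cite{yuyu} constructed bipartite graphs of maximum degree $\Delta$ whose list chromatic number is at least $(\log\Delta)^{2-o(1)}$.
Hence the exponent of the logarithm in Theorem~\ref{thm-round} is best possible. These graphs satisfy $\sigma\le\lceil\log_2\Delta\rceil$,
so the exponent of $\sigma(G)$ in Corollary~\ref{cor-char} is best possible as well.

We prove Theorem~\ref{thm-round} in Section~\ref{sec-degree}, by minimizing the largest eigenvalue of a matrix which records the conflicts
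in a fractional solution. Rounding while preserving the sums with many undecided terms goes back to Beck and Fiala~\cite{bf}, and second-order
analysis of a potential is used in discrepancy theory in~\cite{blv,pv}. We sum the second variation over projected coordinate vectors,
as in the proof that stable harmonic maps to spheres of dimension at least three are constant~\cite{leung}.
In Section~\ref{sec-thin}, we arrange a thin graph into levels and prove Theorem~\ref{thm-thin} using overlapping windows of levels,
in the spirit of Baker~\cite{baker}. Theorem~\ref{thm-main} and the corollaries are derived in Section~\ref{sec-main},
and Theorem~\ref{thm-pack} in Section~\ref{sec-pack}.

\section{Graphs with bounded maximum degree}\label{sec-degree}

For a symmetric matrix $M$ with non-negative entries, let $\rho(M)$ denote its largest eigenvalue. Recall that $\rho(M)$ is at least
every entry of $M$, is at most the largest row sum, and is a continuous non-decreasing function of the entries.
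If the non-zero entries form a connected graph, then by the Perron--Frobenius theorem $\rho(M)$ is simple and has a positive eigenvector.

We also need the standard perturbation formulas, see~\cite[Chapter II]{kato}. Let $N(\tau)$ be a real symmetric matrix depending analytically on $\tau$.
Suppose that $N(0)$ has eigenvalues $\rho_1>\rho_2\ge\rho_3\ge\dots$, with orthonormal eigenvectors $\psi_1,\psi_2,\ldots$.
Then the largest eigenvalue $\rho(\tau)$ of $N(\tau)$ is analytic near $0$, and
\begin{equation}\label{eq-pert}
\rho'(0)=\psi_1^TN'(0)\psi_1,\qquad
\rho''(0)=\psi_1^TN''(0)\psi_1+2\sum_{j\ge2}\frac{(\psi_j^TN'(0)\psi_1)^2}{\rho_1-\rho_j}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-round}]
Let $\ell=\log(\Delta K)$ and $\beta=\ell/\delta$. Note that $\ell\ge1$ and $\delta K\ge1000$.
Let $\Gamma$ be the union of the lists, and let $e_d$ for $d\in\Gamma$ be the standard basis of the Euclidean space $\RR^\Gamma$.

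A \emph{state} $p$ assigns to each vertex $x$ a vector $p_x\in[0,1]^\Gamma$ which is zero outside $L(x)$. Let
\[Q_x(p)=\frac{\ell}{K}\sum_{d\in L(x)}p_x(d)(1-p_x(d)),\]
so that $0\le Q_x(p)\le\ell/4$. A \emph{conflict} of $p$ is an ordered triple $(u,v,c)$ such that $uv\in E(H)$, $p_u(c)>0$ and $p_v(c)>0$.
For any triple $(u,v,c)$, define
\[W_p(u,v,c)=\exp\bigl(\beta(p_u(c)+p_v(c)-1)+Q_u(p)+Q_v(p)\bigr).\]
Let $M(p)$ be the symmetric matrix indexed by $V(H)$ whose $(u,v)$-entry is the sum of $W_p(u,v,c)$ over all $c$ such that $(u,v,c)$ is a conflict of $p$.
We say that $p$ is \emph{admissible} if
\begin{itemize}
\item $\rho(M(p))\le1$,
\item $\sum_dp_x(d)\ge\alpha(x)|L(x)|-\delta K$ for every vertex $x$ contained in a conflict, and
\item $\sum_dp_x(d)\ge\alpha(x)|L(x)|-2\delta K$ for every other vertex $x$.
\end{itemize}
The state given by $p_x(d)=\max(\alpha(x)-\delta,0)$ for $d\in L(x)$ is admissible. Indeed, each of its conflicts satisfies
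$p_u(c)+p_v(c)\le1-2\delta$, and so every row sum of $M(p)$ is at most $\Delta K\exp(-2\ell+\ell/2)<1$.

Choose an admissible state $p$ with as few conflicts as possible. If it has none, then the sets $\varphi(x)=\{d:p_x(d)>0\}$ form the required set coloring.
Suppose for a contradiction that $p$ has a conflict. Let $X$ be the vertex set of a component of the graph formed by the edges which appear in conflicts.
For $x\in X$, let $D(x)$ be the set of colors which appear in conflicts containing $x$.

\begin{claim}\label{cl-many}
Every $x\in X$ satisfies $|D(x)|>\delta K$, and $0<p_x(d)<1$ for all $d\in D(x)$.
\end{claim}
\begin{subproof}
Each conflict satisfies $W_p(u,v,c)\le\rho(M(p))\le1$, and thus $p_u(c)+p_v(c)\le1$. Both terms are positive, which gives the second assertion.

If $|D(x)|\le\delta K$, then set $p_x(d)$ to zero for all $d\in D(x)$. This removes all conflicts containing $x$, creates no new ones, and does not increase $Q_x$.
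The sum of the coordinates of $p_x$ drops by at most $\delta K$. We obtain an admissible state with fewer conflicts, which is a contradiction.
\end{subproof}

Let $\PP$ be the compact set of states obtained from $p$ by changing only the values $p_x(d)$ with $x\in X$ and $d\in D(x)$, while preserving the sum at each vertex.
For $p'\in\PP$, let $N(p')$ be the matrix indexed by $X$ whose $(u,v)$-entry is the sum of $W_{p'}(u,v,c)$ over the conflicts $(u,v,c)$ \emph{of $p$}.
Choose $p'\in\PP$ minimizing $\rho(N(p'))$; then $\rho(N(p'))\le\rho(N(p))\le1$.

Every conflict of $p'$ is a conflict of $p$. Hence $M(p')$ is entrywise at most $N(p')$ on the diagonal block indexed by $X$, and agrees with $M(p)$ elsewhere.
It follows that $p'$ is admissible, and by the choice of $p$, it has the same conflicts as $p$. Replacing $p$ by $p'$ does not change $X$, the sets $D(x)$, or $\PP$.
We can therefore assume that $p$ itself minimizes $\rho(N(\cdot))$ on $\PP$.

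Let $\rho_1>\rho_2\ge\dots$ be the eigenvalues of $N(p)$, with orthonormal eigenvectors $\psi_1,\psi_2,\ldots$, where $\psi_1$ is positive.
For the rest of the proof, $(u,v,c)$ denotes a \emph{random} conflict with $u,v\in X$, chosen with probability
\[\psi_1(u)\psi_1(v)W_p(u,v,c)/\rho_1.\]
This distribution is invariant under exchanging $u$ and $v$, and $\Pr[v=x]=\psi_1(x)^2$.
Let $f_j(x)=\psi_j(x)/\psi_1(x)$ and $\lambda_j=1-\rho_j/\rho_1$. The random variables $f_j(v)$ are orthonormal, and so are the variables $f_j(u)$.
Moreover, $\E[f_j(u)f_j(v)]=1-\lambda_j$, and thus
\begin{equation}\label{eq-grad}
\E\bigl[(f_j(u)-f_j(v))^2\bigr]=2\lambda_j.
\end{equation}
Let $w_x(d)=\Pr[c=d\mid v=x]$; this is a probability distribution on $D(x)$. Let $\omega=3/(\delta K)$, and note that $\omega<1$.

A \emph{direction} $z$ assigns to each $x\in X$ a vector $z_x\in\RR^\Gamma$ which is zero outside $D(x)$ and whose coordinates sum to zero.
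By Claim~\ref{cl-many}, we have $p+\tau z\in\PP$ whenever $|\tau|$ is small enough. Hence the function $\rho(\tau)=\rho(N(p+\tau z))$ satisfies
$\rho'(0)=0$ and $\rho''(0)\ge0$. Note that
\begin{equation}\label{eq-Q}
Q_x(p+\tau z)=Q_x(p)-\frac{2\ell}{K}\langle p_x,z_x\rangle\,\tau-\frac{\ell}{K}\|z_x\|^2\,\tau^2.
\end{equation}

\begin{claim}\label{cl-first}
For every $x\in X$, the vector $w_x-\frac{2\delta}{K}p_x$ is constant on $D(x)$. In particular, $w_x(d)\le\omega$ for every color $d$.
\end{claim}
\begin{subproof}
By (\ref{eq-pert}), (\ref{eq-Q}) and the symmetry between $u$ and $v$, every direction $z$ satisfies
\[0=\frac{\rho'(0)}{\rho_1}=2\,\E\Bigl[\beta z_v(c)-\frac{2\ell}{K}\langle p_v,z_v\rangle\Bigr]
=2\beta\sum_{x\in X}\psi_1(x)^2\Bigl\langle w_x-\frac{2\delta}{K}p_x,\;z_x\Bigr\rangle.\]
This gives the first assertion. Consequently, the values of $w_x$ on $D(x)$ differ by at most $2\delta/K$.
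The smallest of them is at most $1/|D(x)|<1/(\delta K)$, and the bound follows.
\end{subproof}

For any real function $F$ of the random conflict, the Cauchy--Schwarz inequality gives
$\E[F1_{c=d}\mid v]^2\le w_v(d)\,\E[F^21_{c=d}\mid v]$. Summing over $d$ and using Claim~\ref{cl-first}, we obtain
\begin{equation}\label{eq-cs}
\E\bigl\|\E[Fe_c\mid v]\bigr\|^2\le\omega\,\E[F^2].
\end{equation}
The same holds when we condition on $u$ instead.

Let $V_x$ be the space of vectors which are zero outside $D(x)$, have coordinate sum zero, and are orthogonal to $p_x$.
It has codimension at most two in $\RR^{D(x)}$, and by Claim~\ref{cl-first} it is orthogonal to $w_x$.
Thus if $z_x\in V_x$ for all $x\in X$, then
\begin{equation}\label{eq-mean}
\E[z_v(c)\mid v]=0\qquad\text{and}\qquad\E[z_u(c)\mid u]=0.
\end{equation}

\begin{claim}\label{cl-second}
If $z_x\in V_x$ for all $x\in X$, then
\[\frac{4\ell}{\beta^2K}\,\E\|z_v\|^2\le\E\bigl[(z_u(c)+z_v(c))^2\bigr]+2\sum_{j\ge2}\frac{\E[f_j(u)z_v(c)]^2}{\lambda_j}.\]
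\end{claim}
\begin{subproof}
Let $Y=z_u(c)+z_v(c)$. By (\ref{eq-Q}),
\[W_{p+\tau z}(u,v,c)=W_p(u,v,c)\exp\Bigl(\beta Y\tau-\frac{\ell}{K}\bigl(\|z_u\|^2+\|z_v\|^2\bigr)\tau^2\Bigr).\]
Hence (\ref{eq-pert}) gives
\[0\le\frac{\rho''(0)}{\rho_1}=\beta^2\,\E[Y^2]-\frac{4\ell}{K}\,\E\|z_v\|^2+2\beta^2\sum_{j\ge2}\frac{\E[f_j(u)Y]^2}{\lambda_j}.\]
Finally, $\E[f_j(u)Y]=\E[f_j(u)z_v(c)]$ by (\ref{eq-mean}).
\end{subproof}

We now construct directions which cannot all satisfy this inequality. Let $\lambda=\sqrt\omega$ and $J=\{i:\lambda_i\le\lambda\}$.
Note that $1\in J$ and $\omega\le\lambda$. Let $s:V(H)\to\{-1,1\}$ take opposite values on the two parts of $H$, and let $\Pi_x$ be the orthogonal projection
of $\RR^\Gamma$ onto $V_x$. For $i\in J$ and $d\in\Gamma$, define the direction $z^{i,d}$ by
\[z^{i,d}_x=s(x)f_i(x)\,\Pi_xe_d.\]
Consider the random vectors
\[Z_i=s(v)f_i(v)\,\Pi_ve_c\qquad\text{and}\qquad Z'_i=s(u)f_i(u)\,\Pi_ue_c.\]
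Orthogonal projections are symmetric, so $z^{i,d}_v(c)$ and $z^{i,d}_u(c)$ are the $d$-th coordinates of $Z_i$ and $Z'_i$, respectively.
Furthermore, $\sum_d\|\Pi_xe_d\|^2=\dim V_x\ge\delta K/2$ by Claim~\ref{cl-many}. Summing Claim~\ref{cl-second} over all $i\in J$ and $d\in\Gamma$ therefore yields
\begin{equation}\label{eq-sum}
\frac{2\ell\delta}{\beta^2}|J|\le\sum_{i\in J}\E\|Z_i+Z'_i\|^2+2\sum_{i\in J}\sum_{j\ge2}\frac{\|\E[f_j(u)Z_i]\|^2}{\lambda_j}.
\end{equation}

Let us first note that the projections change the vectors only a little. The sum $\sum_{d\in D(x)}\|e_d-\Pi_xe_d\|^2$ equals the codimension of $V_x$
in $\RR^{D(x)}$, which is at most two. By Claim~\ref{cl-first},
\begin{equation}\label{eq-res}
\E\|Z_i-s(v)f_i(v)e_c\|^2\le2\omega\,\E[f_i(v)^2]=2\omega,
\end{equation}
and symmetrically for $Z'_i$. We estimate the right side of (\ref{eq-sum}) in three parts.

\begin{claim}\label{cl-edge}
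For every $i\in J$, we have $\E\|Z_i+Z'_i\|^2\le18\lambda$.
\end{claim}
\begin{subproof}
Since $s(u)=-s(v)$, the vector $Z_i+Z'_i$ is the sum of $s(u)(f_i(u)-f_i(v))e_c$ and two error terms bounded in (\ref{eq-res}).
By (\ref{eq-grad}), its expected squared norm is at most $3(2\lambda+2\omega+2\omega)\le18\lambda$.
\end{subproof}

\begin{claim}\label{cl-high}
For every $i\in J$, we have $\sum_{j\notin J}\|\E[f_j(u)Z_i]\|^2/\lambda_j\le6\lambda$.
\end{claim}
\begin{subproof}
By Bessel's inequality applied in each coordinate, the sum is at most $\lambda^{-1}\E\|\E[Z_i\mid u]\|^2$.
Write $Z_i=Fe_c+B$, where $F=s(v)f_i(v)$. By (\ref{eq-cs}), Jensen's inequality and (\ref{eq-res}),
\[\E\|\E[Z_i\mid u]\|^2\le2\,\E\|\E[Fe_c\mid u]\|^2+2\,\E\|B\|^2\le6\omega=6\lambda^2.\qedhere\]
\end{subproof}

\begin{claim}\label{cl-low}
For every $j\in J\setminus\{1\}$, we have $\sum_{i\in J}\|\E[f_j(u)Z_i]\|^2/\lambda_j\le2\lambda$.
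\end{claim}
\begin{subproof}
Let $F=(f_j(u)-f_j(v))/\sqrt{\lambda_j}$, so that $\E[F^2]=2$ by (\ref{eq-grad}). By (\ref{eq-mean}) we have $\E[f_j(v)Z_i]=0$, and thus
\[\frac{\E[f_j(u)Z_i]}{\sqrt{\lambda_j}}=\E[FZ_i]=\E\bigl[f_i(v)\cdot s(v)\Pi_v\E[Fe_c\mid v]\bigr].\]
Now apply Bessel's inequality to the orthonormal variables $f_i(v)$. Since $\Pi_v$ does not increase norms, the sum in the statement is at most
$\E\|\E[Fe_c\mid v]\|^2$. By (\ref{eq-cs}), this is at most $2\omega\le2\lambda$.
\end{subproof}

By Claims~\ref{cl-edge}, \ref{cl-high} and~\ref{cl-low}, the right side of (\ref{eq-sum}) is at most $(18+12+4)\lambda|J|$.
Since $J\ne\emptyset$ and $\beta=\ell/\delta$, we conclude that $\delta^3\le17\ell\lambda$. Squaring and substituting $\lambda^2=3/(\delta K)$ gives
$K\le867\delta^{-7}\ell^2$, contrary to the assumption on $K$.
\end{proof}

We apply Theorem~\ref{thm-round} to divide the lists of an arbitrary graph $G$ of bounded degree into parts that do not interact.
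A \emph{splitting} of a list assignment $L$ in $G$ is a sequence of list assignments $L_1,\ldots,L_q$ such that $L_i(v)\subseteq L(v)$ for all $i$ and $v$,
and $L_i(u)\cap L_j(v)=\emptyset$ whenever $i\ne j$ and the vertices $u$ and $v$ are equal or adjacent. Let
\[\err(K,\Delta)=K^{7/8}(\log\Delta)^{1/4}.\]

\begin{corollary}\label{cor-split}
There exists a constant $C_0\ge1$ with the following property. Let $\Delta\ge3$ and $K>0$, and let $L$ be a list assignment for a graph $G$
of maximum degree at most $\Delta-1$.
\begin{itemize}
\item[(a)] If all lists have size at most $K$ and $\theta_1,\theta_2\ge0$ sum to $1$, then $L$ has a splitting $L_1,L_2$ such that
$|L_i(v)|\ge\theta_i|L(v)|-C_0\err(K,\Delta)$ for all $i$ and $v$.
\item[(b)] If $q$ is a positive integer and all lists have size at most $qK$, then $L$ has a splitting $L_1,\ldots,L_q$ such that
$|L_i(v)|\ge|L(v)|/q-C_0\err(K,\Delta)$ for all $i$ and $v$.
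\end{itemize}
\end{corollary}
\begin{proof}
Let $y=K/\log^2\Delta$, so that $\err(K,\Delta)=y^{-1/8}K$. If $y\le1$, then empty lists satisfy both statements. Hence, assume that $y>1$, and in particular $K>1$.

For (a), let $H$ be the bipartite graph on $V(G)\times\{1,2\}$ in which $(u,1)$ is adjacent to $(v,2)$ when $u$ and $v$ are equal or adjacent.
Its maximum degree is at most $\Delta$. Give $(v,i)$ the list $L(v)$ and let $\alpha(v,i)=\theta_i$.
Fix a constant $\gamma\ge1$ such that $\gamma^7x^{1/8}\ge1000(2+\log x)^2$ for all $x\ge1$, and let $\delta=\gamma y^{-1/8}$.
Since $\log(\Delta K)\le(2+\log y)\log\Delta$, we have $\delta^7K\ge1000\log^2(\Delta K)$.
If $\delta\le1$, then Theorem~\ref{thm-round} gives (a) with the error term $2\delta K=2\gamma\err(K,\Delta)$. If $\delta>1$, then empty lists achieve this bound.

For (b), we apply (a) recursively. Suppose that an assignment $L'$ with lists of size at most $nK$ is to be divided into $n\ge2$ parts.
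Let $n_1=\lfloor n/2\rfloor$ and $n_2=\lceil n/2\rceil$, and take a splitting $L'_1,L'_2$ of $L'$ such that
\[|L'_i(v)|\ge\frac{n_i}{n}|L'(v)|-2\gamma\err(nK,\Delta).\]
The error term is at least $1$, so we can discard colors to ensure that $|L'_i(v)|\le n_iK$ without violating this inequality.
We then divide $L'_i$ into $n_i$ parts. Since $n_i\ge n/3$,
\[\frac{|L'_i(v)|}{n_i}\ge\frac{|L'(v)|}{n}-6\gamma n^{-1/8}\err(K,\Delta).\]
Since $n_i\le2n/3$, the values $n^{-1/8}$ along any branch of the recursion sum to at most $\sum_{j\ge0}(2/3)^{j/8}$, which is a constant.
\end{proof}

\section{Thin graphs}\label{sec-thin}

A thin graph may have vertices of arbitrarily large degree. We show that it can be arranged into levels so that a bounded number of consecutive levels
induces a graph of bounded degree, while each vertex has few neighbors far above it.

\begin{lemma}\label{lemma-levels}
Let $G$ be a $(t,R)$-thin graph, let $r$ be a positive integer, and let $\Delta=32t(2R)^{r+2}$.
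There exists a function $h:V(G)\to\{0,1,2,\ldots\}$ such that every vertex $v$ has
\begin{itemize}
\item[(H1)] fewer than $t$ neighbors $u$ with $h(u)\ge h(v)+2$, and
\item[(H2)] fewer than $\Delta$ neighbors $u$ with $h(u)\ge h(v)-r$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider a set $A\subseteq V(G)$, and let $S$ be the set of vertices with at least $\Delta$ neighbors in $A$.
Form $A'$ by keeping each vertex of $A$ independently with probability $8t/\Delta$. By Chebyshev's inequality, each vertex of $S$ has at least $t$
neighbors in $A'$ with probability at least $1/2$. Since $G$ is thin, we have $|S|/2\le R\,\E|A'|$, that is,
\begin{equation}\label{eq-heavy}
|S|\le\frac{16tR}{\Delta}|A|=\frac{|A|}{4(2R)^{r+1}}.
\end{equation}

Start with $h$ identically zero. As long as some vertex $v$ violates (H1) or (H2), increase $h(v)$ by one.
Consider any moment of this procedure, and for each integer $i$, let $U_i=\{v:h(v)\ge i\}$.
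If $i\ge1$, then every $v\in U_i$ has at least $t$ neighbors in $U_{i+1}$ or at least $\Delta$ neighbors in $U_{i-r-1}$.
Indeed, this was true when $h(v)$ was increased from $i-1$ to $i$, and the sets only grow. By thinness and (\ref{eq-heavy}),
\[|U_i|\le R|U_{i+1}|+\frac{|U_{i-r-1}|}{4(2R)^{r+1}}\qquad\text{for }i\ge1.\]
Let $\mu$ be the maximum of $(2R)^i|U_i|$ over all integers $i$. The inequality shows that $(2R)^i|U_i|\le\mu/2+\mu/4$ for $i\ge1$.
Hence the maximum is attained for some $i\le0$, and $\mu=|V(G)|$. Therefore no value of $h$ ever exceeds $\log_2|V(G)|$, and the procedure terminates.
\end{proof}

We call $h(v)$ the \emph{level} of $v$. We color the graph by moving a window down through the levels. In each step, the vertices in the window
set aside a small fraction of their remaining colors and share it among the classes of a proper coloring.

\begin{proof}[Proof of Theorem~\ref{thm-thin}]
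Let $G$ be a $(t,R)$-thin graph with a proper coloring $\kappa:V(G)\to\{1,\ldots,q\}$, and let $L$ assign lists of size at least $b$. Let
\[\theta=\eps/6,\qquad r=\lceil\theta^{-2}\rceil,\qquad\delta=\frac{\theta}{r(r+2)},\qquad K=b-(t-1)a.\]
Note that $(1-\theta)^r\le e^{-1/\theta}\le\theta$. Let $\Delta$ and $h$ be given by Lemma~\ref{lemma-levels}.
We have $1/\delta=O(\eps^{-5})$ and $\log\Delta=O(\eps^{-2}\log(tR))$. Thus if $C_1$ is large enough, then $K/q\ge(C_0/\delta)^8\log^2\Delta$, and consequently
\begin{equation}\label{eq-err}
C_0\err(K,\Delta)\le\delta K\qquad\text{and}\qquad C_0\err(K/q,\Delta)\le\delta K/q.
\end{equation}

For an integer $j$, let $G_j$ be the subgraph induced by the vertices with levels in $\{j,\ldots,j+r\}$. By (H2), its maximum degree is at most $\Delta-1$.
We gradually enlarge sets $\varphi(v)$, which are initially empty and never have more than $a$ elements. For $j=\max h,\ \max h-1,\ \ldots,\ -r$ in this order,
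perform the following operations.
\begin{itemize}
\item[(1)] For every vertex $v$ of level $j$, choose a set $S(v)$ of $K$ colors from $L(v)$, none of which belongs to $\varphi(u)$ for a neighbor $u$ of $v$.
\item[(2)] Now $S$ is a list assignment for $G_j$. Use Corollary~\ref{cor-split}(a) to find a splitting $P,S'$ of $S$ in $G_j$, with proportions $\theta$ and $1-\theta$.
\item[(3)] Use Corollary~\ref{cor-split}(b), with $K/q$ in place of $K$, to find a splitting $P_1,\ldots,P_q$ of $P$ in $G_j$.
\item[(4)] For every $v\in V(G_j)$ of level greater than $j$, add colors of $P_{\kappa(v)}(v)$ to $\varphi(v)$ until they run out or $|\varphi(v)|=a$.
\item[(5)] Replace $S$ by $S'$ on $V(G_j)$.
\end{itemize}
At the beginning of step $j$, only vertices of level at least $j+2$ have received any colors. By (H1), at most $(t-1)a$ colors are therefore excluded
at a vertex in (1), and so this operation is possible.

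We claim that $\varphi$ remains a set coloring, and that after (1) the set $S(v)$ is disjoint from $\varphi(u)$ whenever $v\in V(G_j)$ and $u\in V(G)$ is
equal or adjacent to $v$. Suppose this holds after (1) in step $j$. The colors added to $\varphi(v)$ in (4) belong to $S(v)$, so they are new at $v$ and
were not used earlier on its neighbors. Colors added at two adjacent vertices in this step come from different parts of the splitting in (3), and so they differ.
All added colors come from $P$, so $S'$ retains the required disjointness by (2). Finally, each vertex of $G_{j-1}$ either belongs to $G_j$ or is handled by (1)
in the next step. This proves the claim.

It remains to count the colors offered to a vertex $v$. For $0\le i\le r$, consider the step $j=h(v)-i$. By (\ref{eq-err}) and induction on $i$, before (2) we have
$|S(v)|\ge((1-\theta)^i-i\delta)K$. Hence
\[|P_{\kappa(v)}(v)|\ge\bigl(\theta(1-\theta)^i-(i+2)\delta\bigr)\frac Kq.\]
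The vertex $v$ takes part in (4) for $i=1,\ldots,r$. The total number of colors offered to it is thus at least
\[\bigl(1-\theta-(1-\theta)^{r+1}-r(r+2)\delta\bigr)\frac Kq\ge(1-3\theta)\frac Kq\ge\Bigl(1-\frac\eps2\Bigr)(1+\eps)a\ge a.\]
Therefore, in the end $\varphi$ is an $(L:a)$-coloring of $G$.
\end{proof}

Let us remark that this proof uses thinness only to obtain the function $h$.

\section{List $k$-colorable graphs}\label{sec-main}

The next lemma combines the lists which show that $K_{k,k^k}$ is not list $k$-colorable~\cite{ert} with a random choice of lists as in~\cite{alon}.

\begin{lemma}\label{lemma-thin}
For $k\ge2$, every list $k$-colorable graph $G$ is $(k,k^{2k})$-thin.
\end{lemma}
\begin{proof}
Let $A\subseteq V(G)$, and let $S$ be the set of vertices outside $A$ with at least $k$ neighbors in $A$.
Label the vertices of $A$ by $1,\ldots,k$ independently and uniformly at random. A vertex of $S$ sees all labels on its neighbors with probability at least $k!/k^k$.
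Fix a labeling for which the set $S'\subseteq S$ of such vertices has size at least $|S|k!/k^k$.

Give each vertex of $A$ with label $i$ the list $\{(i,1),\ldots,(i,k)\}$. Give each vertex of $S'$ a list $\{(1,j_1),\ldots,(k,j_k)\}$, where all second
coordinates are chosen independently and uniformly from $\{1,\ldots,k\}$. For a fixed choice of colors on $A$, a vertex of $S'$ sees its whole list on its neighbors in $A$
with probability at least $k^{-k}$, independently of the other vertices of $S'$. Hence $G[A\cup S']$ is colorable from these lists with probability at most
$k^{|A|}\exp(-|S'|k^{-k})$. This probability is $1$, and so $|S'|\le k^k|A|\log k$. It follows that the number of vertices with at least $k$ neighbors in $A$ is at most
\[|A|+|S|\le\Bigl(1+k^{2k}\,\frac{\log k}{k!}\Bigr)|A|\le k^{2k}|A|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $G$ be list $k$-colorable. By Lemma~\ref{lemma-thin}, Theorem~\ref{thm-thin} applies with $q=t=k$ and $R=k^{2k}$. Thus lists of size
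\[(k-1)a+(1+\eps)ka+O(\eps^{-44}k^3\log^2k)\]
suffice, which proves (ii). For $\eps=1/(2k)$, this size is $(2k-\frac12)a+O(k^{47}\log^2k)$, which proves (iii).

For $a\ge k$, part (i) follows from (ii) with $\eps=1$. Suppose that $a<k$. Let $H$ be the graph on $V(G)\times\{1,\ldots,a\}$ in which $(u,i)$ and $(v,j)$
are adjacent when $i\ne j$ and the vertices $u$ and $v$ are equal or adjacent. Clearly $H$ is $a$-colorable.
If $(v,j)$ has at least $(k+1)a$ neighbors in a set $A\subseteq V(H)$, then $v$ has at least $k$ neighbors in the projection of $A$ to $V(G)$.
Hence $H$ is $((k+1)a,ak^{2k})$-thin. By Theorem~\ref{thm-thin} with $\eps=1$, the graph $H$ is list $(b:k)$-colorable for some $b=O(ak^2\log^2k)$.

Let $L$ assign lists of size at least $b$ to $G$. Give $(v,i)$ the list $L(v)$, and choose sets of size $k$ in $H$ from these lists.
This yields a splitting $L_1,\ldots,L_a$ of $L$ in $G$ with all lists of size $k$. Since $G$ is list $k$-colorable, it has a proper coloring from each $L_i$.
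Together, these $a$ colorings form an $(L:a)$-coloring.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-union}]
By adding isolated vertices, we can assume that $V(G_1)=V(G_2)$. Given lists $L$ of the stated size, find an $(L:k_2)$-coloring $\varphi$ of $G_1$,
using Theorem~\ref{thm-main}(ii) with $\eps=1$ or Theorem~\ref{thm-main}(iii). Any proper coloring of $G_2$ from the lists $\varphi(v)$ is proper in $G_1$ as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-char}]
By Lemma~\ref{lemma-thin}, the graph $G$ is $(t,2^t)$-thin for $t=\lceil2\ch(G)\log_2\ch(G)\rceil$, which gives the first bound.
The second one is Theorem~\ref{thm-thin} with $a=\eps=1$, $t=\sigma(G)$ and $R=2^t$.

For the algorithm, let $n=|V(G)|$. For $k=2,3,\ldots$, run the procedure from the proof of Lemma~\ref{lemma-levels} with $t=k$, $R=k^{2k}$ and $r=36$,
and abort it if some level exceeds $\log_2n$. Each run makes $O(n\log n)$ increments. Output the first $k$ for which the run is not aborted.
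By Lemma~\ref{lemma-thin} and the proof of Lemma~\ref{lemma-levels}, we have $k\le\ch(G)\le n$.
The resulting function $h$ is all that the proof of Theorem~\ref{thm-thin} needs for $a=\eps=1$, and thus $\ch(G)=O(\chi(G)k^2\log^2k)$.
\end{proof}

\section{List packing}\label{sec-pack}

A packing must use every color of every list, including those lost in a splitting. We deal with this by splitting the lists in a power of the graph
and placing the lost colors by interpolation.

\begin{proof}[Proof of Theorem~\ref{thm-pack}]
Let $G$ be list $k$-colorable, and let $\kappa:V(G)\to\{1,\ldots,k\}$ be a proper coloring. By Lemma~\ref{lemma-thin}, we can apply Lemma~\ref{lemma-levels}
with $t=k$, $R=k^{2k}$ and $r=1$, obtaining levels $h$ and a number $\Delta=k^{O(k)}$. Let $G_0$ be the spanning subgraph of $G$ formed by the edges whose ends
have levels differing by at most one. By (H2), its maximum degree is at most $\Delta-1$.

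Let $T=4k$, and let $G_1$ join the pairs of distinct vertices at distance at most $T$ in $G_0$. The maximum degree of $G_1$ is at most $\Delta^T-1$. Let
\[m=\bigl\lceil(C_0T)^8\log^2(\Delta^T)\bigr\rceil\qquad\text{and}\qquad K=Tm=O(k^{13}\log^2k).\]
Consider an assignment $L$ of lists of size $K$. It suffices to find bijections $\pi_v:L(v)\to\{1,\ldots,K\}$ such that
\begin{equation}\label{eq-pack}
\pi_u(c)\ne\pi_v(c)\qquad\text{for every edge $uv$ of $G$ and every $c\in L(u)\cap L(v)$},
\end{equation}
since then the maps $v\mapsto\pi_v^{-1}(n)$ for $n=1,\ldots,K$ are the required colorings.

By Corollary~\ref{cor-split}(b), $L$ has a splitting $L_1,\ldots,L_T$ in $G_1$ with all lists of size at least $m-m/T$.
For a color $c$ and a vertex $v$, let $g_c(v)$ be the minimum of $T$ and of all the numbers $i+\dist_{G_0}(u,v)$ such that $c\in L_i(u)$.
Then $g_c(v)\in\{1,\ldots,T\}$, and the values of $g_c$ at the ends of an edge of $G_0$ differ by at most one.
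Moreover, $g_c(v)=i$ for $c\in L_i(v)$, because any vertex $u$ with $c\in L_j(u)$ for some $j\ne i$ is at distance greater than $T$ from $v$ in $G_0$.

Sort the colors $c\in L(v)$ by $g_c(v)$, and cut the resulting sequence into blocks $B_1(v),\ldots,B_T(v)$ of size $m$.
A color $c$ with $g_c(v)=i$ is preceded by at least $(i-1)(m-m/T)\ge(i-2)m$ colors, and it is followed by at least $(T-i)(m-m/T)\ge(T-i-1)m$ colors.
Thus the index of its block differs from $i$ by at most one. Consequently, if $uv\in E(G_0)$ and $c\in B_i(u)\cap B_j(v)$, then $|i-j|\le3$.

Partition $\{1,\ldots,K\}$ into sets $I_1,\ldots,I_T$ of size $m$, with indices taken modulo $T$. We will let $\pi_v$ map $B_i(v)$ onto $I_{i+4\kappa(v)}$ for every $i$.
This guarantees (\ref{eq-pack}) for the edges of $G_0$. Indeed, if $|i-j|\le3$ and $i+4\kappa(u)\equiv j+4\kappa(v)\pmod{4k}$, then $i=j$ and $\kappa(u)=\kappa(v)$.

The remaining edges are handled by the matching argument used for degenerate graphs in~\cite{ccdk}. Choose the bijections $\pi_v$ in non-increasing order of levels.
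By (H1), at most $k-1$ edges outside $G_0$ join $v$ to earlier vertices. For each $i$, each of these edges forbids a matching of pairs in
$B_i(v)\times I_{i+4\kappa(v)}$. The allowed pairs form a bipartite graph with parts of size $m$ and minimum degree at least $m-k+1\ge m/2$,
which has a perfect matching by Hall's theorem. These perfect matchings define $\pi_v$, and (\ref{eq-pack}) holds for all edges.
\end{proof}

\end{document}
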